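\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}
\newcommand{\law}{\mathcal L}\newcommand{\hh}{\mathsf h}
\newcommand{\wh}{\widehat}\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}\newcommand{\sg}{\sigma}

\begin{document}
\title[Absolute continuity of stationary distributions]{Absolute continuity of
stationary distributions of multivariate generalized Ornstein--Uhlenbeck
processes with algebraic contraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

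\begin{abstract}
The distribution $\mu$ of $\sum_{n\ge0}A^n\zeta_n$ on $\R^d$ is studied, where
$A$ is a contracting matrix with algebraic eigenvalues and the $\zeta_n$ are
i.i.d.\ and discrete with finite entropy. This class contains stationary
distributions of Poisson driven generalized Ornstein--Uhlenbeck processes and
homogeneous self-affine measures. It is proved that $\mu$ is absolutely
continuous if the entropy rate exceeds the rate of volume contraction on every
nonzero $A$-invariant quotient of $\R^d$. The opposite strict inequality on one
quotient makes $\mu$ singular. In the remaining case the problem is reduced to
a canonical quotient on which the two rates are equal. Jordan blocks, repeated
eigenvalues and exact overlaps are allowed. The values of $\zeta_n$ may be
arbitrary real vectors unless $A$ has a Pisot--Salem family of eigenvalues, in
which case they are assumed algebraic.
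\end{abstract}
\maketitle

\section{Introduction}

Let $\{(N_t,L_t),t\ge0\}$ be a compound Poisson process on $\R\times\R^d$ whose
first component is a Poisson process, and let $A$ be an invertible real
$d\times d$ matrix of spectral radius less than $1$. The generalized
Ornstein--Uhlenbeck process given by $dV_t=(A-I)V_{t-}\,dN_t+dL_t$ has the
stationary distribution
\begin{equation}\label{mu}
\mu=\law\Big(\int_0^{\infty-}A^{N_{s-}}\,dL_s\Big)
   =\law\Big(\sum_{n=0}^\infty A^n\zeta_n\Big).
\end{equation}
Here the $\zeta_n$ are the increments of $\{L_t\}$ between successive jump
times of $\{N_t\}$. They are independent with a common distribution $\rho$,
which we take to be discrete with finite entropy and finite logarithmic moment.
This holds whenever the L\'evy measure has finite support. We ask when $\mu$ is
absolutely continuous.

For $d=1$ and $A=c^{-1}$ the question was taken up by Lindner and Sato
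\cite{LS1,LS2}. They obtained singularity for Pisot numbers $c$ and for small
entropy, and sufficient conditions for absolute continuity valid for almost all
$c$. If $\rho$ has two atoms, then $\mu$ is a Bernoulli convolution and the
question goes back to Erd\H os \cite{Er} and Garsia \cite{Ga}. Typical
parameters were treated by Solomyak \cite{So} and Shmerkin \cite{Sh}, and
algebraic parameters under conditions on the Mahler measure by Varj\'u
\cite{Va} and Kittle \cite{Ki}. Recently Cheng, Fang, Ma and Zhang
\cite{C1,C2} showed that a Bernoulli convolution with algebraic non-Salem
$c\in(1,2)$ is absolutely continuous exactly when its entropy rate exceeds
$\log c$, and they determined when the density lies in $L^r$. Section 1.4 of
\cite{C2} describes related one-dimensional results of Kittle and Kogler, Cohen,
Hokanson, and Jiang and Xi. These are the closest predecessors of the present
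paper.

For $d\ge2$ there are dimension formulas for similarities (Hochman \cite{H2})
and for diagonal matrices (Rapaport \cite{R2}, Rapaport and Ren \cite{RR}).
Absolute continuity is known for typical parameters in several families (see
\cite{Sh0,So2}), and for algebraic similarities whose entropy is large compared
with the contraction rate (Kittle and Kogler \cite{KK}).

In this paper we find the threshold for all matrices with algebraic eigenvalues,
in every dimension. For an $A$-invariant subspace $W$, let $\Delta(W)$ be the
entropy rate of the partial sums in \eqref{mu} modulo $W$, minus the rate at
which $A$ contracts volume on $\R^d/W$. If some $\Delta(W)$ is negative, then
$\mu$ is easily seen to be singular. Our main result, Theorem \ref{main}, says
that $\mu$ is absolutely continuous if $\Delta(W)>0$ for all $W\ne\R^d$. Its
only further assumption is that either $A$ has no Pisot--Salem family of
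eigenvalues, or $A$ and the atoms of $\rho$ are algebraic. If $\Delta$ is
nonnegative, there is a largest quotient on which it vanishes, and we show that
$\mu$ is absolutely continuous if and only if its image in that quotient is.
We do not decide the question for this critical quotient itself, which includes
the open cases of Salem numbers (for quartic ones see \cite{OA}).
Transcendental eigenvalues are not treated.

The method is to show that the terms with indices between $-bT$ and $-T$ smooth
the distribution at unit scale, in $L^1$, up to an error smaller than any fixed
power of $1/b$. Errors from disjoint ranges of indices multiply, a principle
taken from \cite{Va,Ki}. As in \cite{Sh}, we split the series into a part of
full dimension and a thin part which supplies Fourier decay. The treatment of
the first part adapts ideas of Hochman \cite{H1,H2}; that algebraic contractions
permit arbitrary translations was discovered by Rapaport \cite{R1}. For the thin
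part we count the frequencies at which the decay is weak. Rounding defects, the
Subspace Theorem and sums of randomly shifted copies of a frequency are also
used for this purpose in \cite{C1,C2}. Our counting estimate, Proposition
\ref{count}, differs from theirs in that it holds for an arbitrarily weak decay
and does not use any $L^q$ dimension. This is why no condition on the geometry
of $A$ is needed.

Section 2 contains the main theorem and reduces it to a conditional version.
Section 3 collects facts on entropy, and Section 4 deals with the part of full
dimension. The arithmetic input is given in Section 5 and the counting estimate
in Section 6. The proof is completed in Section 7, and Section 8 gives
applications.

Throughout, $A$ is real and invertible, and its eigenvalues are algebraic and of
modulus less than $1$. We fix an inner product for which $\kappa=\|A\|<1$ and
write $B$ for the adjoint of $A$. Cubes and integer parts of vectors refer to an
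orthonormal basis. We put $\chi=-\log|\det A|$, and let
$f(z)=\sum_{k=0}^lf_kz^k$ be a nonzero integer polynomial of least degree with
$f(A)=0$. Shannon entropy, differential entropy and mutual information are
written $H$, $\hh$ and $I$. From now on $c$ and $C$ are positive constants which
may change from line to line.

\section{The entropy rates and the main theorem}

Only the series in \eqref{mu} matters, so $\rho$ may be any discrete
distribution with finite entropy and finite logarithmic moment. It is useful to
allow side information. A \emph{system} consists of $A$ and an i.i.d.\ sequence
$(\zeta_n,E_n)_{n\in\Z}$, where $\law(\zeta_n)=\rho$ and $E_n$ takes countably
many values. Let $\cE$ be generated by all the $E_n$, and put
$S_n=\sum_{j=0}^{n-1}A^j\zeta_j$ and $X=\lim S_n$. For an $A$-invariant subspace
$W$ let
\[
h(W)=\lim_{n\to\infty}\frac1nH(S_n\bmod W\mid\cE),\qquad
\chi(W)=-\log|\det A_{\R^d/W}|,
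\]
and $\Delta(W)=h(W)-\chi(W)$. By subadditivity the limit exists and is an
infimum. The system is called \emph{supercritical} if $\Delta(W)>0$ for all
invariant $W\ne\R^d$. In statements about $\mu=\law(X)$, the $E_n$ are constant.

\begin{lem}\label{gap}
Suppose that $\Delta\ge0$. Then there is a smallest invariant subspace $W_0$
with $\Delta(W_0)=0$, and $\Delta$ is bounded away from $0$ on the invariant
subspaces $W\subsetneq W_0$.
\end{lem}

\begin{proof}
We have $\Delta(\R^d)=0$. Since $h$ is submodular and $\chi$ is modular,
\[
\Delta(W\cap W')\le\Delta(W)+\Delta(W')-\Delta(W+W')\le\Delta(W)+\Delta(W').
\]
This gives $W_0$. Suppose that $W_k\subsetneq W_0$ and $\Delta(W_k)\to0$. The
subspaces $\bigcap_{k\ge n}W_k$ increase, so they equal a fixed
$W\subsetneq W_0$ for large $n$. Each is the intersection of at most $d$ of the
$W_k$ with $k\ge n$. Hence $\Delta(W)=0$, a contradiction.
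\end{proof}

We say that $A$ has a \emph{Pisot--Salem family} if it has an eigenvalue $\la$
such that $1/\la$ is an algebraic integer and every Galois conjugate of $\la$ in
the open unit disc is an eigenvalue of $A$. For $d=1$ this means that $1/|A|$ is
a Pisot number (possibly an integer) or a Salem number. Consider the following
conditions.
\begin{itemize}
\item[(a)] $A$ has no Pisot--Salem family.
\item[(b)] In some basis of $\R^d$, the entries of $A$ and the coordinates of
the atoms of $\rho$ are algebraic.
\end{itemize}

\begin{thm}\label{main}
Assume {\rm(a)} or {\rm(b)}.

{\rm(i)} If $\Delta(W)<0$ for some invariant $W$, then $\mu$ is singular.

{\rm(ii)} If $\Delta(W)>0$ for all invariant $W\ne\R^d$, then $\mu$ is
absolutely continuous. For every $M$ its density $g$ satisfies
$\|g(\cdot+y)-g\|_1=O(|\log|y||^{-M})$ as $y\to0$.

{\rm(iii)} If $\Delta\ge0$, then $\mu$ is absolutely continuous if and only if
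its image in $\R^d/W_0$ is absolutely continuous.
\end{thm}

Some assumption like (a) or (b) is necessary in (ii). Simon and V\'ag\'o
\cite{SV} found singular projections of the natural measure on the Sierpi\'nski
carpet with $A=1/3$ and entropy rate $\log8$.

We shall deduce the theorem from the following statement, proved in Section 7.

\begin{thm}\label{cond}
For a supercritical system satisfying {\rm(a)} or {\rm(b)}, the conditional
distribution of $X$ given $\cE$ almost surely has a density $g_\cE$, and
$\E\|g_\cE(\cdot+y)-g_\cE\|_1=O(|\log|y||^{-M})$ for every $M$.
\end{thm}

Call a positive integer $m$ \emph{admissible} if $z\mapsto z^m$ is injective on
the roots of $f$. All large primes are admissible. As $f(0)\neq0$, for such $m$
the element $z^m$ generates the algebra $\Q[z]/(f)$. Thus $A$ is a rational
polynomial in $A^m$, the two matrices have the same invariant subspaces, and
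$\Q(\la^m)=\Q(\la)$ for each root $\la$. Also, $A^m$ satisfies (a) if $A$ does.

\begin{proof}[Proof of Theorem \ref{main}]
Recall that $\mu$ is either singular or absolutely continuous. Indeed, let
$\Gamma$ be the countable group generated by the values of all $A^n\zeta_n$. If
a Lebesgue null set $D$ has $\mu(D)>0$, then the tail event $\{X\in D+\Gamma\}$
has probability $1$.

(i) Passing to the quotient, we may assume $h(\{0\})<\chi'<\chi$. By Markov's
inequality, for large $n$ the atoms of $S_n$ of mass at least $e^{-n\chi'}$ have
total mass at least $c$. Since $X=S_n+A^nX'$ with $X'$ independent of $S_n$ and
of law $\mu$, a set of volume $O(e^{n(\chi'-\chi)})$ has $\mu$-measure at least
$c/2$. Thus $\mu$ is not absolutely continuous.

(ii) This is Theorem \ref{cond} with constant $E_n$.

(iii) The `only if' part is clear. For the converse let $W_0\ne\{0\}$ and let
$m$ be admissible. Put $\eta_n=\sum_{j=0}^{m-1}A^j\zeta_{mn+j}$ and
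$E_n=\eta_n\bmod W_0$. In each class $e$ that occurs choose an atom $x(e)$ of
$\eta_0$ whose norm is within $1$ of the infimum. Then $A^m$,
$\eta_n-x(E_n)$ and $E_n$ form a system on $W_0$. Its entropy rate modulo an
invariant $W\subsetneq W_0$ is at least
\[
mh(W)-H(E_0)=m(\chi(W)-\chi(W_0))+m\Delta(W)-o(m).
\]
By Lemma \ref{gap} it is supercritical for large $m$. It inherits (a). It also
inherits (b), because by supercriticality the values of
$A^{mn}(\eta_n-x(E_n))$ span $W_0$. By Theorem \ref{cond}, given $\cE$ the
vector $X$ has a density on the coset $X+W_0$, which is $\cE$-measurable. A
Lebesgue null set meets almost every coset in a null set, and the assertion
follows.
\end{proof}

\section{Entropy and variance at a given scale}

Let $Z$ be a standard Gaussian vector independent of everything else, and let
$G_t$ be the density of $A^tZ$, $t\in\Z$. For a square integrable random vector
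$Y$ put
\[
H_t(Y|\cE)=\hh(A^{-t}Y+Z\mid\cE)-\hh(Z),\qquad \delta_t=H_{t+1}-H_t .
\]
Since $A^{-t}Y+Z-\lfloor A^{-t}Y\rfloor$ has bounded second moment,
\begin{equation}\label{disc}
|H_t(Y|\cE)-H(\lfloor A^{-t}Y\rfloor\mid\cE)|\le C .
\end{equation}
Let $Y'=A^{-t}Y$, and let $Z'$ be an independent Gaussian vector with covariance
$I-AB$. Then
\begin{align*}
\delta_t(Y|\cE)&=I(Y';Y'+AZ\mid Y'+AZ+Z',\cE),\\
\chi-\delta_t(Y|\cE)&=\hh(Y'+Z\mid\cE)-\hh(Y'+AZ\mid\cE).
\end{align*}
Hence $0\le\delta_t\le\chi$. Both $H_t$ and $\delta_t$ are concave in the
distribution of $Y$. Therefore they do not increase under further conditioning,
and do not decrease when an independent vector is added to $Y$.

\begin{lem}\label{fisher}
If $\nu$ is the conditional distribution of $A^{-t}Y$ given $\cE$, then
\[
c\,(\E\|\nu*\nabla G_0\|_1)^2\le\chi-\delta_t(Y|\cE)
\le C\,(\E\|\nu*\nabla G_1\|_1)^{2/3}.
\]
\end{lem}

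\begin{proof}
Let $J(p)=\int|\nabla p|^2/p$ be the Fisher information. It decreases under
convolution, and $(1-\kappa^2)I\le I-AB\le I$. So de Bruijn's identity gives
\[
cJ(\nu*G_0)\le\hh(\nu*G_0)-\hh(\nu*G_1)\le CJ(\nu*G_1).
\]
By the Cauchy--Schwarz inequality, $\|\nabla p\|_1^2\le J(p)$. For $p=\nu*G_1$
the score $\nabla p/p$ is a conditional expectation of a fixed Gaussian vector,
so its fourth moment is at most $C$. H\"older's inequality then gives
$J(p)\le C\|\nabla p\|_1^{2/3}$. Now use Jensen's inequality.
\end{proof}

Put $\Phi(x,n)=x\log(e+n/x)$, which is increasing in both variables. We use two
elementary facts. If at most $n$ random variables $w_j$ take values in a fixed
finite set, then by concavity
\begin{equation}\label{sparse}
H((w_j)_j)\le C\,\Phi\Big(\sum_j\PP(w_j\ne0),n\Big).
\end{equation}
Further, for $y\ge1$ and $a,b,V>0$,
\begin{equation}\label{invert}
\Phi(x,n)\ge aVy\ \text{ and }\ n\le Ve^{by}\quad\Longrightarrow\quad
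x\ge c(a,b)V,
\end{equation}
because $\Phi(\ep V,n)\le\ep(b+2+\log(1/\ep))Vy$ for $\ep\le1$.

Let $v_t(Y|\cE)$ be the supremum of $\E|A^{-t}(Y-\E[Y|\cF])|^2$ over all
$\sg$-fields $\cF\supset\cE$, on any extension of the probability space, given
which $A^{-t}Y$ lies in a translate of the unit cube.

\begin{lem}\label{var}
{\rm(i)} For integers $a<b$,
\[
H_b(Y|\cE)-H_a(Y|\cE)\le C+C\,\Phi\Big(\sum_{a\le t<b}v_t(Y|\cE),\,b-a\Big).
\]

{\rm(ii)} If $Y_1,\dots,Y_k$ are independent and $\sum_iv_t(Y_i)\ge a>0$, then
$\delta_t(\sum_iY_i)\ge c(a)>0$, where $c(a)$ does not depend on $k$.
\end{lem}

\begin{proof}
(i) Let $\cF_a$ be generated by $\cE$ and $\lfloor A^{-a}Y\rfloor$. Let $w_t$ be
a point of $\Z^d$ nearest to $A^{-t-1}(Y-\E[Y|\cF_t])$, and let $\cF_{t+1}$ be
generated by $\cF_t$ and $w_t$. Given $\cF_t$, the vector $A^{-t}Y$ lies in a
unit cube. Thus $|w_t|\le C$ and $\PP(w_t\ne0)\le Cv_t(Y|\cE)$. By \eqref{disc},
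$H_b-H_a\le C+H(w_a,\dots,w_{b-1})$, and \eqref{sparse} applies.

(ii) Let $t=0$. Choose independent $\sg$-fields attaining at least half of each
supremum. The conditional variances are independent, bounded by $d$, and have
total expectation at least $a/2$. By the Paley--Zygmund inequality their sum is
at least $a/4$ with probability bounded below in terms of $a$. On this event
discard summands until the sum lies in $[a/4,a/4+d]$. The centered conditional
law of the remaining sum then has variance at least $a/4$ and fourth moment at
most $C(a)$. Such laws form a weakly compact set on which $\delta_0$ is
continuous. It is also positive there, since $\delta_0(Y)=0$ would make $Y$
independent of $Y+AZ$, hence constant. Conditioning and discarding did not
increase $\delta_0$.
\end{proof}

\section{Flatness of supercritical systems}

In this section the system is supercritical and $\zeta_0$ takes values in a
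finite set $F$. Conditions (a) and (b) are not needed. Let $\nu_{s,t}$ be the
conditional distribution of $\sum_{s<j\le t}A^{-j}\zeta_{-j}$ given $\cE$.

\begin{lem}\label{blocks}
There are $\alpha,c>0$ such that for every large $n$ we have $v_t(S_n|\cE)\ge c$
for some $t\ge(1+\alpha)n$.
\end{lem}

\begin{proof}
Define the level of a vector $x\ne0$ as the largest $t$ with $|A^{-t}x|\le1$. A
difference of two values of $S_n$ has the form $\sum_{a\in F}P_a(A)a$, where
$\deg P_a<n$ and $P_a$ has coefficients $0,\pm1$. Reduction modulo $f$
represents $(P_a)_{a\in F}$ by a vector in $\Q^r$, $r=l|F|$, with numerators and
common denominator at most $C^n$. Hence any $r+1$ differences satisfy a
nontrivial linear relation with integer coefficients at most $C^n$ in absolute
value. If $C'$ is large, their levels cannot be pairwise more than $C'n$ apart,
for the term of lowest level in the relation could not be cancelled. So the
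levels of all nonzero differences lie in at most $r$ intervals of length $2C'n$.

Suppose that no level lies in $[a-C_0,b]$, where $\kappa^{-C_0}>\sqrt d$. Then
two values $x,x'$ of $S_n$ with $\lfloor A^{-a}x\rfloor=\lfloor A^{-a}x'\rfloor$
satisfy $|A^{-b}(x-x')|\le1$. Thus $H_b(S_n|\cE)-H_a(S_n|\cE)\le C$.

Choose $\alpha$ with $(1+2\alpha)\chi<h(\{0\})$. As $t$ runs from
$\lceil(1+\alpha)n\rceil$ to $\infty$, $H_t(S_n|\cE)$ grows from at most
$(1+\alpha)n\chi+C$ to at least $nh(\{0\})-C$. Therefore it grows by at least
$cn$ on some interval of length at most $Cn$ in this range. Lemma \ref{var}(i)
and \eqref{invert} finish the proof.
\end{proof}

\begin{prop}\label{flat}
If $\psi\in L^1(\R^d)$ and $\int\psi=0$, then
$\lim_{t\to\infty}\E\|\nu_{s,t}*\psi\|_1=0$ for every $s$. Consequently
$H_N(S_N|\cE)=N\chi-o(N)$.
\end{prop}

\begin{proof}
The quantity $\E\|\nu_{s,t}*\psi\|_1$ decreases in $t$ and increases in $s$. So
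\[
\cN(\psi)=\lim_{s\to\infty}\lim_{t\to\infty}\E\|\nu_{s,t}*\psi\|_1
\]
is a seminorm on $L^1$, bounded by $\|\psi\|_1$ and invariant under translations
$\tau_x$ and under push-forward by $A$. Therefore
\[
W=\{w:\cN(\psi-\tau_{uw}\psi)=0\text{ for all }u\in\R,\ \psi\in L^1\}
\]
is an invariant subspace.

We claim that $W\ne\{0\}$. Lemma \ref{blocks}, with $n$ growing rapidly, gives
infinitely many disjoint blocks $Y=\sum_{s<j\le t}A^{-j}\zeta_{-j}$, $s\geq 0$,
with $v_0(Y|\cE)\ge c$. Fix $K>0$, take a large integer $p$, and multiply the
blocks by $A^p$, which amounts to shifting the indices. Select finitely many of
the resulting blocks, all with $j>p$, and independent side information for each,
so that the following holds: conditionally, each block has diameter at most
$\sqrt d\,\kappa^p$, and the expected conditional variances have their sum in
$[K,K+1]$. The sum of the conditional covariance matrices has variance
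$O(K\kappa^{2p})$. As $p\to\infty$ along a subsequence, it therefore converges
in probability to a nonrandom matrix of trace at least $K$. Let $\gamma_K$ be
the centered Gaussian law with this covariance. By Lindeberg's theorem, the
centered conditional law of the sum of the blocks converges weakly to $\gamma_K$
in probability. Hence $\cN(\psi)\le\|\gamma_K*\psi\|_1$ for every $\psi\in L^1$.
Let $w_K$ be a unit eigenvector for the largest eigenvalue of the covariance.
Then $\tau_{uw_K}\gamma_K-\gamma_K\to0$ in total variation as $K\to\infty$, so
any limit point of $w_K$ belongs to $W$.

Let $\pi$ be the projection onto $\R^d/W$. Averaging the translates of $\psi$
over large balls of $W$ gives $\cN(\psi)\le\|\pi_*\psi\|_1$. If $W=\R^d$, this
is the first assertion. Otherwise, for $s<s'$, independence and dominated
convergence give
\[
\lim_{t\to\infty}\E\|\nu_{s,t}*\psi\|_1\le\E\,\cN(\nu_{s,s'}*\psi)
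\le\E\|\pi_*\nu_{s,s'}*\pi_*\psi\|_1 .
\]
The quotient system is supercritical. By induction on $d$, the right-hand side
tends to $0$ as $s'\to\infty$ when $\int\psi=0$.

Finally, $\delta_t(S_N|\cE)\ge\delta_t(S_t|\cE)$ for $0\le t\le N$, and
$\delta_t(S_t|\cE)\to\chi$ by Lemma \ref{fisher}. Sum over $t<N$.
\end{proof}

\section{Rounding defects}

Let $a_1,\dots,a_s\in\R^d$. A \emph{Pisot--Salem factor} of
$(A;a_1,\dots,a_s)$ consists of an eigenvalue $\la$ with $1/\la$ an algebraic
integer, and numbers $b_1,\dots,b_s\in\Q(\la)$, not all zero, with the following
property: for every embedding $\sg:\Q(\la)\to\C$ with $|\sg\la|<1$ there is a
linear map $\ell_\sg:\R^d\to\C$ such that $\ell_\sg(A^na_i)=\sg(\la^nb_i)$ for
all $i$ and $n\ge0$. We call $(A;a_1,\dots,a_s)$ \emph{nonresonant} if the
vectors $A^na_i$ span $\R^d$ and one of the following holds: $A$ satisfies (a);
or $A$ and the $a_i$ are algebraic in some basis and there is no Pisot--Salem
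factor.

\begin{lem}\label{nonres}
Consider a supercritical system with finitely valued $\zeta_0$ which satisfies
{\rm(a)} or {\rm(b)}. Let $a_1,\dots,a_s$ be the possible values of
$\zeta_0-\tilde\zeta_0$, where $\tilde\zeta_0$ is a conditionally independent
copy of $\zeta_0$ given $E_0$. Then $(A^m;a_1,\dots,a_s)$ is nonresonant for
every admissible $m$.
\end{lem}

\begin{proof}
As $A$ is a rational polynomial in $A^m$, the spans for $A$ and $A^m$ agree, and
a Pisot--Salem factor for $A^m$ yields one for $A$. So let $m=1$. Modulo the
span of the $A^na_i$, the sum $S_n$ is $\cE$-measurable. By supercriticality the
span is $\R^d$.

Suppose that there is a Pisot--Salem factor, and let
$W=\bigcap_\sg\ker\ell_\sg$. The $\ell_\sg$ are nonzero eigenforms of $A$ with
distinct eigenvalues, permuted by complex conjugation. Hence $W$ is a proper
invariant subspace and $\chi(W)=-\sum_{|\sg\la|<1}\log|\sg\la|$. Given $\cE$,
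the class $S_n\bmod W$ is determined by a number $x=\sum_{j<n}\la^jb_{i(j)}$. A
fixed integer multiple of $\la^{-n}x$ is an algebraic integer, whose image under
each embedding $\sg$ is $O(n\max(1,|\sg\la|^{-n}))$. There are at most
$Cn^Ce^{n\chi(W)}$ such numbers. So $\Delta(W)\le0$, a contradiction.
\end{proof}

For the rest of this section and the next, $(A;a_1,\dots,a_s)$ is nonresonant.
For $\xi\in\R^d$ let $K_{i,j}=\lfloor\langle\xi,A^{-j}a_i\rangle+1/2\rfloor$ if
$j\ge0$, and $K_{i,j}=0$ if $j<0$. Define the \emph{defects}
$w_j(\xi)=(w_{i,j})_{i}\in\Z^s$ and the quantities $\|\xi\|_j\geq 0$ by
\[
w_{i,j}=\sum_{k=0}^lf_kK_{i,j-k},\qquad
\|\xi\|_j^2=\sum_{i=1}^s\sum_{k=0}^l
\operatorname{dist}(\langle\xi,A^{k-j}a_i\rangle,\Z)^2 .
\]
The function $\|\cdot\|_j$ is bounded, even and subadditive, and
$\|B^u\xi\|_j=\|\xi\|_{j-u}$. Since $f(A)=0$, there is $\eta>0$ with
\begin{equation}\label{defect}
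\eta\,|w_j(\xi)|\le\|\xi\|_j,\qquad j\ge l .
\end{equation}

We use the following consequence of the Subspace Theorem, due to Evertse
\cite[Theorem 2]{Ev}; in this form it is \cite[Proposition 6.2.1]{EG}. Let
$\mathbb K$ be a number field with absolute values normalized for the product
formula. Let $S$ be a finite set of places containing the infinite ones, and let
$v\in S$ and $\ep>0$. If $x_1,\dots,x_m$ are $S$-integers with no vanishing
nonempty subsum, then
\begin{equation}\label{evertse}
\Big|\sum_px_p\Big|_v\,\prod_p\prod_{u\in S}|x_p|_u\ \ge\
c(\mathbb K,S,m,\ep)\,\max_p|x_p|_v
\Big(\prod_{u\in S}\max_p|x_p|_u\Big)^{-\ep}.
\end{equation}

\begin{prop}\label{determine}
There is $\gamma\in(0,1)$ with the following property. Let $R$ and $m$ be given
and $n\ge n_0(R,m)$. Suppose that $|\xi|,|\xi'|\le R$ and that
$w_j(\xi)=w_j(\xi')$ for all $j\in[0,n)$ outside at most $m$ intervals of total
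length at most $\gamma n$. Then $|B^{-t}(\xi-\xi')|\le1$ for all $t\le\gamma n$.
\end{prop}

It is essential that $\gamma$ does not depend on $m$.

\begin{proof}
Let $\mathbb K\subset\C$ be a Galois number field containing the roots of $f$.
If (a) fails, let it also contain the entries of $A$ and of the $a_i$ in the
algebraic basis. Put
\[
P_i(z)=\sum_jw_{i,j}z^j=f(z)\sum_jK_{i,j}z^j .
\]
The series $P_i$ has bounded integer coefficients, and
\begin{equation}\label{holo}
P_i(z)/f(z)-\langle\xi,A(A-z)^{-1}a_i\rangle\quad
\text{is holomorphic for }|z|<1 .
\end{equation}
For a root $\la$ of $f$, let $\Pi_\la(\xi)$ be the vector of coefficients of the
principal parts at $\la$ of $P_1/f,\dots,P_s/f$. It is a linear expression in
derivatives of the $P_i$ at $\la$, so
\[
\Pi_\la(\xi)=\sum_{j\ge0}Q_\la(j,w_j(\xi))\,\la^j .
\]
Here $Q_\la$ is polynomial in $j$ and linear in $w_j$, has coefficients in
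$\Q(\la)$, and satisfies $Q_{\sg\la}=\sg Q_\la$ for
$\sg\in\operatorname{Gal}(\mathbb K/\Q)$. The series converges in $\mathbb K_v$
for every place $v$ with $|\la|_v<1$. Call a linear form $\ell$ over $\mathbb K$
a \emph{relation at} $\la$ if, for one such $v$, we have $\ell(\Pi_\la(\xi))=0$
in $\mathbb K_v$ for all $\xi$. Let $\cR_\la$ be the span of all forms $\sg\ell$
with $\ell$ a relation at $\sg^{-1}\la$. Then $\cR_{\sg\la}=\sg\cR_\la$.

\emph{Step 1. For every eigenvalue $\la$, the space $\cR_\la$ contains all
forms.} If $1/\la$ is not an algebraic integer, then $|\la|_v<1$ at a finite
place $v$. There $P_i/f\in\Z[[z]]$ is analytic at $\la$, so $\Pi_\la=0$. If a
conjugate $\la'$ with $|\la'|<1$ is not an eigenvalue, then $\Pi_{\la'}=0$ in
$\C$ by \eqref{holo}. In both cases we are done.

Otherwise (a) fails, so the data are algebraic. For each conjugate $\la'$ in the
open unit disc, \eqref{holo} gives $\Pi_{\la'}(\xi)=T_{\la'}\xi$ in $\C$, where
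$T_{\la'}$ is defined over $\mathbb K$ when $\xi$ is regarded as a linear form.
Every form vanishing on the range of $T_{\la'}$ is a relation. Suppose that
$\cR_\la$ is a proper subspace. Being stable under
$\operatorname{Gal}(\mathbb K/\Q(\la))$, it annihilates a vector $y\ne0$ with
entries in $\Q(\la)$. Whenever $\la'=\sg\la$ lies in the open unit disc, it
follows that $\sg y=T_{\la'}\xi_\sg$ for a complex linear form $\xi_\sg$. Let
$k$ be the highest order of a pole occurring in $y$, and let $b_1,\dots,b_s$ be
the coefficients of that order. The coefficient of $(z-\la')^{-j}$ in
$A(A-z)^{-1}$ is $-A(A-\la')^{j-1}\pi_{\la'}$, with $\pi_{\la'}$ the spectral
projection. Hence $\ell_\sg=-\xi_\sg\circ A(A-\la')^{k-1}\pi_{\la'}$ satisfies
$\ell_\sg(a_i)=\sg b_i$ and $\ell_\sg((A-\la')^ja_i)=0$ for $j\ge1$. This is a
Pisot--Salem factor, contrary to assumption.

\emph{Step 2.} Fix finitely many relations whose conjugates span the spaces in
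Step 1. Let $\ell$ be one of them, at a root $\la$ and with place $v$. Let
$I_1,I_2,\dots$ be the exceptional intervals, which we may take disjoint, and
let $j_p=\min I_p$. Put
\[
x_p=\sum_{j\in I_p}\ell\big(Q_\la(j,w_j(\xi)-w_j(\xi'))\big)\la^j
   =\la^{j_p}y_p .
\]
Choose $S\ni v$ so that $\la$ is an $S$-unit and the coefficients of
$\ell\circ Q_\la$ are $S$-integers. In what follows $n$ is large in terms of $R$
and $m$, and $C$ is independent of $R$, $m$ and $\gamma$. We have
$|y_p|_u\le n^Ce^{C|I_p|}$ for all $u\in S$. By the product formula, if
$x_p\ne0$ then
\[
\prod_{u\in S}|x_p|_u\le n^Ce^{C|I_p|},\qquad
|x_p|_v\ge n^{-C}e^{-C|I_p|}|\la|_v^{j_p}.
\]
Also $\prod_{u\in S}\max_p|x_p|_u\le e^{Cn}$. Since $\ell$ is a relation,
$|\sum_px_p|_v\le n^C|\la|_v^n$.

Remove a maximal vanishing subsum from $\sum_px_p$. If any terms remain, apply
\eqref{evertse} to them with $\ep=\gamma$. For each remaining $p$ we get
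\[
|\la|_v^{j_p}\le n^{Cm}e^{C\gamma n}|\la|_v^n .
\]
If $\gamma$ is small, this forces $j_p\ge n/2$. Thus $\sum_px_p$ is equal in
$\mathbb K$ to a subsum involving only indices $j\ge n/2$. Apply any $\sg$ with
$|\sg\la|<1$ to this identity and add the terms with $j\ge n$. We obtain, in
$\C$,
\[
\big|(\sg\ell)\big(\Pi_{\sg\la}(\xi)-\Pi_{\sg\la}(\xi')\big)\big|
\le n^C|\sg\la|^{n/2}.
\]
By Step 1 and \eqref{holo}, all principal parts of the rational functions
$\langle\xi-\xi',A(A-z)^{-1}a_i\rangle$ are $O(e^{-cn})$, with $c$ independent
of $\gamma$. These functions vanish at infinity and the $A^{-j}a_i$ span $\R^d$.
So the principal parts depend linearly and injectively on $\xi-\xi'$. Hence
$|\xi-\xi'|\le Ce^{-cn}$, and it remains to take
$\gamma\log\|B^{-1}\|<c$.
\end{proof}

\section{Counting frequencies of weak decay}

In this section $H_t$, $\delta_t$ and $v_t$ are formed with $B$ in place of $A$.
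We omit integer parts where they are harmless. By a cell of level $L$ we mean a
set $B^L(x+[0,1)^d)$ with $x\in\Z^d$.

\begin{prop}\label{count}
Let $\beta>0$ and $M\ge1$. If $\theta>0$ is small enough, $T\ge T_0(\theta)$
and $L=\theta T$, then
\[
\sum_D\ \sup_{\xi\in D,\ |\xi|\le1}
\exp\Big(-\beta\sum_{L<j\le T}\|\xi\|_j^2\Big)\le\exp(\theta^MT),
\]
where $D$ runs over the cells of level $L$ which meet the unit ball.
\end{prop}

The proof needs a lower bound for the entropy of a union of random sets. It is
obtained by the method of Gilmer \cite{Gi}.

\begin{lem}\label{union}
Let $S$ be a random subset of $\{0,\dots,n-1\}$ with $\PP(j\in S)\le p$ for all
$j$, and let $S^\cup$ be the union of $k$ independent copies. If
$kp\le\tau^2\le1/16$, then there is $x\ge0$ such that
\[
H(S)\le C\Phi(x,n)+np\log(e/\tau),\qquad
H(S^\cup)\ge\tfrac14kx\log\tfrac1{2\tau}.
\]
\end{lem}

\begin{proof}
Let $\pi_j=\PP(j\in S\mid S\cap[0,j))$ and
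$x=\sum_j\E[\pi_j;\pi_j\le\tau]$. The chain rule gives
$H(S)\le\sum_j\E\,\pi_j\log(e/\pi_j)$. Separating the cases $\pi_j\le\tau$ and
$\pi_j>\tau$ and using concavity, we get the first inequality.

Let $\Sigma_j$ be the sum of the $k$ copies of $\pi_j$. Given all the copies of
$S\cap[0,j)$, the probability of $j\in S^\cup$ lies in $[\Sigma_j/2,\Sigma_j]$
whenever $\Sigma_j\le2\tau$. Hence
\[
H(S^\cup)\ge\tfrac12\log\tfrac1{2\tau}\sum_j\E[\Sigma_j;\Sigma_j\le2\tau].
\]
The sum of $k-1$ copies of $\pi_j$ exceeds $\tau$ with probability at most
$\tau$. So $\E[\Sigma_j;\Sigma_j\le2\tau]\ge\frac k2\E[\pi_j;\pi_j\le\tau]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
Parameters are chosen in the following order: a large integer $\Omega$; a set
$\mathcal Y$ of $2\Omega$ large numbers such that $y'\ge e^{2y}$ whenever $y<y'$
belong to $\mathcal Y$; a small $\theta$; a large $T$. The constants
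$c,c_i,C,C_i$ may depend on $\beta$ and $M$, but not on these parameters.

Suppose that the estimate fails. In each cell choose a point attaining at least
half the supremum, and sort these points by the integer part of
$\sum_j\|\xi\|_j^2\le CT$. One class $F$ satisfies
\[
\log|F|\ge\tfrac12\theta^MT+\beta\max_{\xi\in F}\sum_{L<j\le T}\|\xi\|_j^2 .
\]
Also $\log|F|\le\chi L+C$. Put $\Lambda=\log(1/\theta)$ and
$U=\Lambda^{-1}\log|F|$. Let $\xi_0$ be uniform on $F$ and
$q_j=\E\|\xi_0\|_j^2$. Then
\[
\theta^{M+1}T\le U\le\theta T,\qquad\sum_{L<j\le T}q_j\le U\Lambda/\beta .
\]

Call $n\in[\theta^{2/3}T,T]$ \emph{good} if
$\sum_{\gamma n/4\le j\le n}q_j\le C_1U$, where $C_1=12\beta^{-1}\log(4/\gamma)$.
By Markov's inequality the other $n$ have measure at most $\Lambda/12$ with
respect to $dn/n$. The interval $[\theta^{2/3}T,\theta^{1/3}T]$ has measure
$\Lambda/3$. By averaging, it contains a number $V$ such that $n_i=Ve^{y_i}$ is
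good for $\Omega$ elements $y_1<\dots<y_\Omega$ of $\mathcal Y$.

Let $\xi=\pm B^u\xi_0$, with an independent fair sign and an independent shift
$u$ uniform on $\{0,\dots,L-1\}$. By conditioning on the sign and the shift,
\begin{equation}\label{init}
H_{2L}(\xi)\ge H_L(\xi_0)\ge U\Lambda-C,\qquad
p_j:=\E\|\xi\|_j^2=\frac1L\sum_{j-L<i\le j}q_i .
\end{equation}
Let $\Xi$ be the sum of $k=\lfloor V/U\rfloor$ independent copies
$\xi^{(1)},\dots,\xi^{(k)}$ of $\xi$. Note that $k\le\theta^{-M-1}$. For
independent symmetric vectors $Y_i$, insertion of random signs shows that
\begin{equation}\label{add}
\E\Big\|\sum_iY_i\Big\|_j^2\le\sum_i\E\|Y_i\|_j^2 .
\end{equation}

\emph{Step 1. We have $H_{n_i}(\Xi)\ge c_1Vy_i$ for every $i$.} Write $n=n_i$
and $y=y_i$. Cut $[\gamma n/2,n)$ into consecutive intervals of length $L$, the
last possibly shorter. As $n$ is good, the maxima of $p_j$ on these intervals
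add up to at most $CU/L$. Discard the intervals on which the maximum exceeds
$C_2U/n$, and let $J$ be the union of the others. For large $C_2$, the set
$[0,n)\setminus J$ consists of at most $2/\theta$ intervals of total length at
most $\gamma n$. Since $2L\le\gamma n$, Proposition \ref{determine} and
\eqref{init} give
\[
H\big((w_j(\xi))_{j\in J}\big)\ge U\Lambda-C .
\]
Let $S=\{j\in J:w_j(\xi)\ne0\}$. By \eqref{defect}, $\PP(j\in S)\le C_3U/n$ and
the defects are bounded. Hence $H(S)\ge U\Lambda-CU\ge U\Lambda/2$.

Apply Lemma \ref{union} with $\tau^2=C_3e^{-y}$. Its first inequality gives
$C\Phi(x,n)\ge U\Lambda/2-CUy\ge U\Lambda/4$. As $n\le Ue^{(M+1)\Lambda}$, we
get $x\ge cU$ from \eqref{invert}. Thus the union $S^\cup$ of the sets $S^{(1)},
\dots,S^{(k)}$ belonging to the summands of $\Xi$ satisfies
$H(S^\cup)\ge cVy$.

It remains to recover most of $S^\cup$ from $\Xi$. Let $\Xi'$ be the corner of
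the cell of level $n+C_4$ containing $\Xi$, where $C_4$ is so large that
$\|\Xi-\Xi'\|_j\le\eta/8$ for $j\le n$. Let
$S'=\{j\in J:\|\Xi'\|_j\ge\eta/4\}$. Then $H(S')\le H_n(\Xi)+C$, and
$\E|S'|\le CV$ by \eqref{add}. If $j\in S^{(r)}\setminus S'$, then
$\|\xi^{(r)}\|_j\ge\eta$ and $\|\Xi-\xi^{(r)}\|_j\ge\eta/2$. These two events
are independent, so
\[
\PP(j\in S^\cup\setminus S')\le C(kp_j)^2\le Ce^{-2y}.
\]
By \eqref{sparse},
\[
H(S^\cup)\le H(S')+\E|S'|\log2+C\Phi(Cne^{-2y},n)\le H_n(\Xi)+CV .
\]
As $y$ is large, the claim follows.

\emph{Step 2. We have
$\sum_{0\le t<n_{\Omega-1}}v_t(\Xi)\ge c_2(\Omega-2)V$.} The bound $|\Xi|\le k$
does not grow with $T$. So, for $i\ge2$,
\[
H_{n_{i-1}}(\Xi)\le2\chi n_{i-1}\le2\chi V\sqrt{y_i}\le c_1Vy_i/2 .
\]
By Step 1, Lemma \ref{var}(i) and \eqref{invert}, the sum of $v_t(\Xi)$ over
$n_{i-1}\le t<n_i$ is at least $c_2V$. Add these inequalities for
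$2\le i\le\Omega-1$.

\emph{Step 3.} Now let $n=n_\Omega$ and $m=\gamma n/2$, so that
$n_{\Omega-1}\le m/2$. Let $\Xi^\sharp$ be the sum of
$k'=\lceil n/(\Omega V)\rceil$ independent copies of $B^u\Xi$, where $u$ is
independent of $\Xi$ and uniform on $\{0,\dots,m-1\}$. Taking $u$ as side
information and using Step 2, we find for $m/2\le t<m$ that
\[
k'\,v_t(B^u\Xi)\ge\frac{k'}m\sum_{t-m<t'\le t}v_{t'}(\Xi)\ge c_2 .
\]
By Lemma \ref{var}(ii), $\delta_t(\Xi^\sharp)\ge c$ for these $t$. Hence
\begin{equation}\label{lower}
H_{\gamma n}(\Xi^\sharp)\ge c_3n .
\end{equation}
On the other hand, since $n$ is good, \eqref{defect} and \eqref{add} give
\[
\sum_{\gamma n\le j<n}\PP(w_j(\Xi^\sharp)\ne0)
\le Ckk'\sum_{\gamma n/2\le j<n}p_j\le Ckk'U\le Cn/\Omega .
\]
We have $|\Xi^\sharp|\le kk'$, which is bounded independently of $T$. Apply
Proposition \ref{determine} with the single exceptional interval $[0,\gamma n)$,
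and then \eqref{sparse}. This yields
\[
H_{\gamma n}(\Xi^\sharp)\le C+C\Phi(Cn/\Omega,n)\le Cn\,\Omega^{-1}\log\Omega,
\]
which contradicts \eqref{lower} if $\Omega$ is large.
\end{proof}

\section{Absolute continuity}

\begin{proof}[Proof of Theorem \ref{cond}]
\emph{Step 1. Reductions.} For a finite set $F$, replace $\zeta_n$ by
$\zeta_n1_F(\zeta_n)$ and adjoin $\zeta_n1_{F^c}(\zeta_n)$ to $E_n$. This changes
$X$ by a vector measurable with respect to the new side information. It lowers
each $h(W)$ by at most $H(\zeta_01_{F^c}(\zeta_0))$, which tends to $0$ as $F$
exhausts the atoms. By Lemma \ref{gap} the new system is supercritical for large
$F$, and the theorem for it implies the theorem for the old one by averaging. So
we assume that $\zeta_0$ is finitely valued.

Let $m$ be admissible and put
\[
\zeta'_n=\sum_{j=1}^{m-1}A^j\zeta_{mn+j},\qquad\zeta''_n=\zeta_{mn}.
\]
With the corresponding variables $E_j$ these form two independent systems with
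matrix $A^m$. The first has $\Delta'(W)\ge m\Delta(W)-H(\zeta_0)$, so it is
supercritical for large $m$ by Lemma \ref{gap}. The differences $a_i$ of the
second are nonresonant by Lemma \ref{nonres}. From now on we write $A$ for $A^m$
and $\zeta_n$ for $\zeta'_n+\zeta''_n$, so that $S_N=S'_N+S''_N$.

\emph{Step 2. Entropy beyond the natural scale.} Fix $M$ and a small $\theta$.
Let $L=\theta T$ and $N=T-L$, where $T\to\infty$. Let $\mathcal I$ be minus the
logarithm of the conditional probability, given $\cE$, of the observed value of
$\lfloor A^{-N}S'_N\rfloor$. There are at most $Ce^{N\chi}$ possible values, so
$\E(\mathcal I-N\chi)^+\le C$. By Proposition \ref{flat},
$\E\,\mathcal I=N\chi-o(N)$. Hence there are $\ep_N\to0$ such that the event
$\mathcal G=\{\mathcal I\ge N\chi-\ep_NN\}$ has probability at least $1-\ep_N$.

Let $\nu'$ be the conditional distribution of $S'_N$ restricted to $\mathcal G$,
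without normalization. Let $\nu''$ be the conditional distribution of $S''_N$,
and $\nu=\nu'*\nu''$. The random measures $\nu'$ and $\nu''$ are independent.
Write $\wh\nu(z)=\int e^{2\pi i\langle z,x\rangle}\nu(dx)$. We have
$\|\nu'*G_N\|_2^2\le\|\nu'*G_N\|_\infty\le e^{o(T)}$.

Multiplying a positive measure by a character does not increase the $L^2$ norm
of its convolution with a nonnegative kernel. With the kernel $G_N$,
Plancherel's theorem therefore gives
\[
\int_{B^{-T}D}|\wh{\nu'}(z)|^2\,dz\le e^{o(T)}
\]
uniformly over the cells $D$ of level $L$. With a kernel whose Fourier transform
is supported in $\{|B^Tz|\le1\}$, it shows that the integral of $|\wh\nu|^2$ over
any translate of this set is at most $C$ times the integral over the set itself.
Thus
\[
\|\nu*G_T\|_2^2\le C\int_{|B^Tz|\le1}|\wh\nu(z)|^2\,dz .
\]
Here $B^T$ is the $T$-th power of $B$. For some $\beta>0$ depending only on the
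system,
\[
\E|\wh{\nu''}(z)|^2
=\prod_{n=0}^{N-1}\E\cos2\pi\langle z,A^n(\zeta''_0-\tilde\zeta''_0)\rangle
\le C\exp\Big(-\beta\sum_{L<j\le T}\|B^Tz\|_j^2\Big).
\]
The last three estimates and Proposition \ref{count} give
$\E\|\nu*G_T\|_2^2\le\exp(\theta^MT+o(T))$.

A probability density $p$ has $\hh(p)\ge-\log\|p\|_2^2$. Condition on whether
$\mathcal G$ occurs, and on its complement use the lower bound
$\hh(A^TZ)\ge-T\chi$. By Jensen's inequality,
\begin{align*}
\hh(S_N+A^TZ\mid\cE)&\ge-\E\log^+\|\nu*G_T\|_2^2-1-\ep_NT\chi\\
&\ge-\theta^MT-o(T).
\end{align*}
Consequently, for large $T$,
\[
\sum_{t=0}^{T-1}\big(\chi-\delta_t(S_N|\cE)\big)
=\hh(S_N+Z\mid\cE)-\hh(S_N+A^TZ\mid\cE)\le2\theta^MT .
\]
The summands are nonnegative, so one with $T-L/2\le t<T$ is at most
$5\theta^{M-1}$. The conditional law of $A^{-t}S_N$ is distributed as
$\nu_{t-N,t}$, which is a convolution factor of $\nu_{L/2,T}$. Lemma
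\ref{fisher} now gives
\begin{equation}\label{key}
\E\|\nu_{\theta T/2,\,T}*\nabla G_0\|_1\le C\theta^{(M-1)/2},
\end{equation}
with $C$ independent of $\theta$.

\emph{Step 3. Summation over scales.} Let $\phi_0$ be a Schwartz function whose
Fourier transform has compact support and equals $1$ near $0$. Let $\phi_t$ be
its push-forward by $A^t$, and $\varphi=\phi_1-\phi_0$. Choose a Schwartz
function $\psi$ such that $\wh\psi$ has compact support not containing $0$ and
equals $1$ on the support of $\wh\varphi$. Then $\varphi=\varphi*\psi$, and
$\psi=\sum_i\partial_iG_0*\psi_i$ with $\psi_i\in L^1$. In \eqref{key} the
exponent is arbitrary and we may take $\theta=2/b$. So for every $M$ there are
integers $b\ge2$ and $T_0\geq 1$ such that
\[
\E\|\nu_{T,bT}*\psi\|_1\le b^{-M},\qquad T\ge T_0 .
\]
The measure $\nu_{0,t}$ has the independent convolution factors
$\nu_{b^iT_0,b^{i+1}T_0}$, $0\le i<\lfloor\log_b(t/T_0)\rfloor$. Attach one copy
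of $\psi$ to each of them. For the conditional distribution $\mu_\cE$ of $X$ we
obtain
\[
\E\|\mu_\cE*(\phi_{t+1}-\phi_t)\|_1\le\E\|\nu_{0,t}*\varphi\|_1=O(t^{-M}).
\]
Hence $\mu_\cE*\phi_t$ converges in $L^1$ almost surely. Its limit $g_\cE$ is a
density of $\mu_\cE$, and
\[
\E\|g_\cE(\cdot+y)-g_\cE\|_1\le O(t^{1-M})+C|A^{-t}y| .
\]
Taking for $t$ a small multiple of $|\log|y||$ completes the proof.
\end{proof}

\section{Applications}

Without exact overlaps the entropy rates are explicit. The first application
concerns the joint distribution of values and derivatives of a random power
series.

\begin{cor}\label{jets}
Let $\Psi(z)=\sum_{n\ge0}\ep_nz^n$ with i.i.d.\ signs $\ep_n$, possibly biased.
Let $\la_1,\dots,\la_m$ be distinct algebraic numbers with $0<|\la_i|<1$ and
$\operatorname{Im}\la_i\ge0$, none of which is a root of a nonzero polynomial
with coefficients $0,\pm1$. Let $d_i\ge1$, and put $n_i=1$ for real $\la_i$ and
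$n_i=2$ otherwise. Then the distribution of
$(\Psi^{(k)}(\la_i))_{1\le i\le m,\ 0\le k<d_i}$ on $\R^{\sum n_id_i}$ is
absolutely continuous if
\[
H(\ep_0)>\sum_in_id_i\log(1/|\la_i|),
\]
and singular if the opposite strict inequality holds.
\end{cor}

\begin{proof}
The space is $\R[z]/(P)$, where $P$ is the monic real polynomial with the roots
$\la_i$, $\bar\la_i$ of multiplicity $d_i$. The matrix $A$ is multiplication by
$z$, and (b) holds. Modulo any proper invariant subspace $W$, the sum $S_n$
determines $\sum_{j<n}\ep_j\la_i^j$ for some $i$, and hence the signs. So
$h(W)=H(\ep_0)$, while $\chi(W)$ is largest for $W=\{0\}$.
\end{proof}

For instance, let the signs be fair, $\la\in(0,1)$ rational and $d\ge2$. Then
\[
\Big(\sum_n\ep_n\la^n,\ \sum_n\ep_nn\la^n,\ \dots,\ \sum_n\ep_nn^{d-1}\la^n\Big)
\]
has a joint density if and only if $\la^d>1/2$.

We return to \eqref{mu}. Let $a$ be a cyclic vector for $A$ and let
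$L_t=N'_ta$, where $\{N_t\}$ and $\{N'_t\}$ are independent Poisson processes
with parameters $u$ and $v$. With $q=v/(u+v)$ we have
$\PP(\zeta_0=ka)=(1-q)q^k$ for $k\ge0$.

\begin{cor}\label{gou}
{\rm(i)} If $A$ has no Pisot--Salem family, then $\mu$ is absolutely continuous
for all $q$ sufficiently close to $1$.

{\rm(ii)} If $A$ has a Pisot--Salem family, and the eigenvalue $\la$ in its
definition has no conjugate on the unit circle, then $\mu$ is singular for
all $q$.
\end{cor}

\begin{proof}
(i) There are finitely many invariant subspaces $W\ne\R^d$. Fix one, and let $P$
be a primitive integer polynomial of least degree $r$ annihilating
$A_{\R^d/W}$. Its Mahler measure is
\[
\mathsf M=|P(0)|\prod_{P(\la)=0,\ |\la|<1}|\la|^{-1},
\]
with roots counted by multiplicity. We have $\log\mathsf M>\chi(W)$, since
equality would produce a Pisot--Salem family. It suffices to show that
$h(W)\ge\log\mathsf M-o(1)$ as $q\to1$.

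Let $\ep=\sqrt{1-q}$. Put $p(x)=(1-q)q^x$ for $x\ge0$ and $p(x)=(1-q)e^{\ep x}$
for $x<0$. For $q$ near $1$, the function $\log p$ is $\ep$-Lipschitz and
$\int p\le1+\ep$. Two sequences of $n$ integer digits give the same
$S_n\bmod W$ exactly when their generating polynomials differ by $PQ$ with
$Q\in\Z[z]$, $\deg Q<n-r$. Writing $(\cdot)_j$ for the $j$-th coefficient, we see
that the atom given by a polynomial $Y$ has mass at most
\[
\sum_{Q\in\Z^{n-r}}\prod_{j<n}p((Y+PQ)_j)
\le e^{C\ep n}\int_{\R^{n-r}}\prod_{j<n}p((Y+PQ)_j)\,dQ .
\]
For monic $Q$ the Euclidean norm of $PQ$ is at least $\mathsf M$. So the map
$Q\mapsto PQ$ has Gram determinant at least $\mathsf M^{2(n-r)}$. By the
Cauchy--Binet formula, one of its maximal minors is at least
$n^{-r}\mathsf M^{n-r}$ in absolute value. Change variables accordingly and
bound the other $r$ factors by $1$. The mass is then at most
$n^re^{C\ep n}\mathsf M^{r-n}$, as required.

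(ii) We follow Erd\H os \cite{Er}. As $a$ is cyclic, there is $\xi\ne0$ with
$\langle\xi,A^na\rangle=\sum\la'^{\,n}$ for all $n\in\Z$, the sum being over the
conjugates $\la'$ of $\la$ in the unit disc. The distance of this number from
$\Z$ decays exponentially as $n\to\pm\infty$. Since $\wh\rho$ has no zeros,
$|\wh\mu(B^{-m}\xi)|\to\prod_{n\in\Z}|\wh\rho(B^n\xi)|>0$ as $m\to\infty$. Thus
$\mu$ is not absolutely continuous, and hence it is singular.
\end{proof}

\noindent{\it Remark.} By the product formula in Proposition 2.3 of \cite{LS2},
each distribution $\mu^{(k)}$ of that paper has as a convolution factor the
distribution in Corollary \ref{gou} with $d=1$ and the same base and parameter
$q$. So, if the base is algebraic and neither a Pisot nor a Salem number, all
the $\mu^{(k)}$ are absolutely continuous once $q$ is close to $1$.

\end{document}
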